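\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,tikz}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cptwo}{\C\textup{P}^2}
\newcommand{\cptwobar}{\overline{\C\textup{P}}\,\!^2}
\newcommand{\SW}{\operatorname{SW}}
\newcommand{\sw}{\operatorname{sw}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}

\title{An integral blowdown and exotic traces of the trefoil}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the trace of $+1$ surgery on the right-handed trefoil has infinitely many smooth structures. This manifold is simply connected and definite, has $b_2=1$, and is bounded by the Poincar\'e sphere. Coning off its boundary gives a homology projective plane, the del Pezzo surface with an $E_8$ singularity. One of the exotic copies is symplectic with positive canonical class, so the symplectic analog of Koll\'ar's rationality conjecture for such planes fails. The examples come from a blowdown that cannot be induced by a smoothing: we locate the resolution graph of the non-rational singularity $x^2+y^3+z^{13}=0$ in a blowup of the del Pezzo surface, and replace its neighborhood by integral homology balls.
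\end{abstract}

\maketitle

\section{Introduction}

A rational blowdown removes a negative definite plumbing of spheres from a $4$-manifold and glues in a rational homology disk ($\Q$HD). Since the work of Fintushel--Stern \cite{FS1} and Park \cite{Park}, it has been one of the main sources of small exotic manifolds. The disks used in this operation have traditionally been Milnor fibers. A surface singularity with a $\Q$HD smoothing is rational \cite{Wahl}, its graph is severely constrained \cite{SSW}, and it is now known to be weighted homogeneous \cite{BPSS, PS}.

Beke, Plamenevskaya and Starkston \cite{BPS} discovered that symplectic topology offers more blowdowns than deformation theory does. They found resolution graphs with two nodes whose links have Stein $\Q$HD fillings, although the singularities have no $\Q$HD smoothing, and they asked whether the resulting surgery leads to interesting exotica. We show that a blowdown of this unexpected kind, along a different graph, produces exotic structures on a very small definite manifold.

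Let $M$ be the $4$-ball with one $2$-handle attached along the right-handed trefoil with framing $+1$.

\begin{theorem}\label{thm:main}
There are compact smooth $4$-manifolds $M_1,M_2,\dots$, all homeomorphic to $M$, such that no two of $M,M_1,M_2,\dots$ are diffeomorphic.
\end{theorem}

The intersection form of $M$ is that of $\cptwo$, and $\partial M$ is a quotient of $S^3$. Thus Theorem~\ref{thm:main} gives infinitely many smooth structures on a closed $4$-orbifold that has the integral homology of $\cptwo$, a single singular point, and simply connected smooth locus.

Exotic simply connected definite manifolds with boundary go back to Akbulut \cite{Ak}; see \cite{Ca} for recent examples bounded by Brieskorn spheres. Closed definite examples are known when the fundamental group is nontrivial \cite{LLP}. We do not know of an earlier simply connected definite example with spherical boundary. In that situation the boundary has no reduced Floer homology to record the difference between two fillings. We distinguish the manifolds $M_n$ by closing them up with the negative definite $E_8$ plumbing. Exotic copies of $\cptwo\#8\cptwobar$ are of course known \cite{Kot, FS3}; the point is that ours contain this plumbing, which carries the entire negative part of the intersection form.

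One of our examples is symplectic. Koll\'ar \cite{Ko} conjectured that a projective surface with quotient singularities, $b_2=1$ and simply connected smooth locus must be rational. The corresponding statement for symplectic manifolds is false.

\begin{theorem}\label{thm:sympl}
There is a closed symplectic $4$-manifold $(Z_1,\omega)$, homeomorphic to $\cptwo\#8\cptwobar$, with $K^2=1$ and $K\cdot[\omega]>0$, that contains an $E_8$ configuration of symplectic $(-2)$-spheres with simply connected complement. It is not diffeomorphic to a rational surface.
\end{theorem}

The graph that we blow down is $\Gamma$ in Figure~\ref{fig:graphs}, the minimal good resolution graph of $x^2+y^3+z^{13}=0$. This singularity is not rational, so it has no $\Q$HD smoothing. Its link is the Brieskorn sphere $Y=\Sigma(2,3,13)$. The surgery is made possible by the following fact, which we prove along the way.

\begin{prop}\label{prop:filling}
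The link $Y$, with its canonical contact structure, has a strong symplectic filling that is an integral homology ball.
\end{prop}

\begin{figure}[ht]
\centering
\begin{tikzpicture}[scale=0.8]
\draw (0,0)--(3,0); \draw (1,0)--(1,1);
\foreach \x/\l in {0/-3,1/-1,2/-7,3/-2}
 {\fill (\x,0) circle (2.5pt); \node[below] at (\x,-0.05) {$\l$};}
\fill (1,1) circle (2.5pt); \node[right] at (1,1) {$-2$};
\node at (-0.8,0.6) {$\Gamma$};
\begin{scope}[xshift=6cm]
\draw (0,0)--(8,0); \draw (2,0)--(2,1);
\foreach \x in {0,...,8} {\fill (\x,0) circle (2.5pt);}
\fill (2,1) circle (2.5pt);
\node[below] at (8,-0.05) {$-3$};
\node[above] at (8,0.05) {$\Theta_0$};
\node[above] at (7,0.05) {$\Theta_1$};
\node at (-0.8,0.6) {$D$};
\end{scope}
\end{tikzpicture}
\caption{The graph $\Gamma$ and the dual graph $D$. Unlabeled vertices have weight $-2$. The plumbings have boundary $Y$ and $-Y$, respectively.}
\label{fig:graphs}
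\end{figure}

Alfieri--Cavallo--Matkovi\v{c} \cite{ACM} obstructed symplectic $\Q$HD fillings for the canonical structures on most Brieskorn spheres, and $Y$ is one of the cases they leave open. The Akbulut--Kirby contractible manifold bounded by $Y$ is not such a filling \cite{MT, Ca}. Mark and Tosun \cite[Section 3]{MT} observed that an acyclic Stein filling of $Y$ would give an exotic $E(1)$ containing the configuration $D$ of Figure~\ref{fig:graphs}. We go in the opposite direction: we find $D$ in manifolds obtained from $E(1)$ by knot surgery \cite{FS2} on twist knots, and take its complement.

The essential step is to construct the $(-3)$-sphere of $D$ symplectically. We close up a pair of pants with two vanishing disks and a section. Using vanishing disks to lower the genus of a section after knot surgery is an idea of Fintushel--Stern \cite{FS3}, and the smooth picture is related to Fickle's homology balls \cite{Fi}. Unlike in \cite{FS3}, our two vanishing cycles are not parallel. This leaves room for an $\widetilde E_8$ fiber. The passage from one symplectic manifold to an infinite family follows the method of Fintushel--Park--Stern \cite{FPS}.

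Our surgery is not along one of the graphs of \cite{BPS}, and we do not know whether those graphs can give the same manifolds. Nor do we address the classification of the graphs that admit a symplectic blowdown.

In Section~\ref{s:delpezzo} we find $\Gamma$ in a blowup of the del Pezzo surface. Section~\ref{s:sphere} constructs the configuration $D$, and Section~\ref{s:balls} turns its complement into a family of homology balls. In Section~\ref{s:exotic} we perform the blowdowns and prove Theorems~\ref{thm:main} and~\ref{thm:sympl}.

\section{A singular curve on the $E_8$ del Pezzo surface}\label{s:delpezzo}

Let $u,v,x,y$ be coordinates of weights $1,1,2,3$, and let $S\subset\mathbb P(1,1,2,3)$ be the surface
\begin{equation}\label{eq:S}
y^2=x^3-135u^4x-216u^5v-270u^6 .
\end{equation}
The chart $u=1$ of $S$ is a copy of $\C^2$ with coordinates $x,y$, since the equation can be solved for $v$. The only singular point of $S$ is $(0:1:0:0)$, and it has type $E_8$. So $S$ is a del Pezzo surface of degree one with $K_S=\mathcal O(-1)$, and its minimal resolution $\widetilde S$ is diffeomorphic to $\cptwo\#8\cptwobar$.

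Let $F\subset S$ be the curve $x=v^2-10u^2$. Substituting in \eqref{eq:S}, we find that $F$ is given by
\begin{equation}\label{eq:F}
y^2=(v-u)^3(v+4u)^2(v-5u).
\end{equation}
It is an irreducible rational curve with one ordinary cusp and one node. It misses the singular point of $S$, its class is $-2K_S$, and $F^2=4$.

Blow up $\widetilde S$ at the node of $F$. Then blow up one of the two points where the strict transform of $F$ meets the exceptional curve. Call the result $X'$, and let $e_1,e_2$ be the two exceptional classes. The strict transforms of $F$ and of the first exceptional curve are
$$
C=F-2e_1-e_2,\qquad R=e_1-e_2,\qquad\text{with}\quad C^2=-1,\quad R^2=-2,\quad C\cdot R=1 .
$$
Three more blowups resolve the cusp of $C$ to normal crossings and lower its square to $-7$. The resulting surface $X$ has $b_2=14$ and contains two disjoint configurations of spheres, with graphs $\Gamma$ and $E_8$. We denote the configurations by the same symbols, write $\nu$ for a regular neighborhood, and put
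$$
X^\circ=X\setminus(\nu\Gamma\cup\nu E_8).
$$
Both boundary components of $X^\circ$ are homology spheres. Hence $H_1(X^\circ)=0$, and $H_2(X^\circ)\cong\Z$ is the orthogonal complement of the two configurations.

\begin{lemma}\label{lm:kappa}
The orthogonal projection $\kappa$ of $K_X$ to $H_2(X^\circ)$ satisfies $\kappa^2=1$, and $\kappa\cdot[\omega]>0$ for every K\"ahler form $\omega$ on $X$.
\end{lemma}

\begin{proof}
On $X'$ we have $K_{X'}^2=-1$, $K_{X'}\cdot C=1$ and $K_{X'}\cdot R=0$. So the class $K_{X'}+2C+R$ is orthogonal to $C$, $R$ and $E_8$, and has square $1$. Its pullback to $X$ differs from $K_X$ by a class supported on $\Gamma$, and therefore equals $\kappa$. Finally, $K_{X'}+C=-K_S-e_1$ is effective, because the anticanonical curve $v+4u=0$ passes through the node of $F$. Thus $\kappa$ is a nonzero effective class.
\end{proof}

\begin{lemma}\label{lm:pi1}
The manifold $X^\circ$ is simply connected.
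\end{lemma}

\begin{proof}
The complement of $F$ in the chart $u=1$ is Zariski open in $X\setminus(\Gamma\cup E_8)$. Since $H_1(X^\circ)=0$, it suffices to show that $\pi_1(\C^2\setminus F)$ is abelian.

The map $(x,y)\mapsto(x,v)$ is a double cover branched along $L=\{216v=x^3-135x-270\}$, and $F$ is the preimage of the parabola $Q=\{x=v^2-10\}$. So $\pi_1(\C^2\setminus F)$ is a subgroup of the group $G$ obtained from $\pi_1(\C^2\setminus(Q\cup L))$ by killing the square of a meridian of $L$.

We apply the Zariski--van Kampen method to the projection onto the $x$-axis. For real $x>-10$ the three points of the fiber are real. Over $x=0$ they are, in increasing order of $v$, the lower branch of $Q$, the curve $L$, and the upper branch of $Q$. Let $p,r,q$ be their standard meridians, chosen so that $prq$ encircles all three. These generate $G$, and $r^2=1$. By \eqref{eq:F}, there are four singular fibers:
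\begin{itemize}
\item at $x=-10$, the parabola has a vertical tangent;
\item at $x=-9$, the curve $L$ meets the upper branch with multiplicity $3$;
\item at $x=6$, it meets the lower branch with multiplicity $2$;
\item at $x=15$, it meets the upper branch transversely.
\end{itemize}
The fiber $x=-9$ gives $(rq)^3=(qr)^3$. Passing this fiber along a half circle performs three half twists and turns the meridian of the upper branch into $(rq)^{-1}q(rq)$. So the fiber $x=-10$ gives $p=(rq)^{-1}q(rq)$. Passing $x=6$ performs a full twist and turns $r$ into $prp^{-1}$. So the fiber $x=15$ shows that $prp^{-1}$ commutes with $q$.

Put $q_1=rqr$. The first two relations become $qq_1q=q_1qq_1$ and $p=q^{-1}q_1q$. Hence
$$
p^{-1}qp=q^{-1}(q_1^{-1}qq_1)q=q^{-1}(qq_1q^{-1})q=q_1 .
$$
The third relation now says that $r$ commutes with $q_1$, and hence with $q$. Then $p=q$, and $G$ is abelian.
\end{proof}

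\section{A symplectic sphere of square $-3$}\label{s:sphere}

The goal of this section is the following.

\begin{prop}\label{prop:V}
There is a closed symplectic $4$-manifold $V$ containing a configuration $D$ of symplectic spheres as in Figure~\ref{fig:graphs} and a Lagrangian torus $\Lambda$, such that $D$ has a concave neighborhood disjoint from $\Lambda$.
\end{prop}

The manifold $V$ will be a symplectic sum of the Kodaira--Thurston manifold with $E(1)$.

\subsection{A pair of pants}
Let $N$ be the quotient of $\R\times(\R/\Z)^3$, with coordinates $(\alpha,\beta,t,s)$, by the map
$$
\Phi(\alpha,\beta,t,s)=(\alpha+1,\beta+t,t,s).
$$
For $\varepsilon>0$, the form
$$
\omega_N=\varepsilon\,ds\wedge dt+d\alpha\wedge(d\beta-\alpha\,dt)
$$
is $\Phi$-invariant and symplectic. The torus $T=\{\alpha=\beta=0\}$ is symplectic, and the torus $\Lambda=\{t=0,\ \beta=\frac12\}$ is Lagrangian and disjoint from $T$. Near $T$, the substitution $s'=s-\alpha^2/2\varepsilon$ puts the form in product shape:
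\begin{equation}\label{eq:product}
\omega_N=\varepsilon\,ds'\wedge dt+d\alpha\wedge d\beta .
\end{equation}

Choose a smooth odd function $h\colon\R\to[-1,1]$ with $h(\alpha)\geq2\alpha$ on $[0,\frac12]$ and $h(\alpha)=1$ for $\alpha\geq\frac12$. On the pair of pants
$$
\Pi=\big((-1,1)\times\R/\Z\big)\setminus\{(0,0)\}
$$
with coordinates $(\alpha,\beta)$, define the $\R/\Z$-valued functions
$$
\vartheta=\frac1{2\pi}\arg\big((1-h(\alpha))-(1+h(\alpha))e^{2\pi i\beta}\big),
\qquad f=2\vartheta-\chi\beta .
$$
Here $\chi$ is a cutoff function that vanishes near $(0,0)$ and equals $1$ outside the disk of small radius $r_0$ about this point. Inside that disk we treat $\beta$ as a small real number, and we take $|d\chi|\leq 2/r_0$. Direct substitution gives
\begin{equation}\label{eq:values}
\begin{aligned}
(f,\vartheta)&=(-\beta,\,0) &&\text{for }\alpha\leq-\tfrac12, &\qquad
(f,\vartheta)&=(\beta,\,\beta+\tfrac12) &&\text{for }\alpha\geq\tfrac12,\\
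(f,\vartheta)&=(0,\,0) &&\text{for }\beta=0,\ \alpha<0, &
(f,\vartheta)&=(0,\,\tfrac12) &&\text{for }\beta=0,\ \alpha>0,
\end{aligned}
\end{equation}
and $f=\frac12$ on the line $\beta=\frac12$. Let $P$ be the image in $N$ of the graph $\{t=f,\ s=\vartheta\}$ over $\Pi$.

\begin{lemma}\label{lm:pants}
If $r_0$ and then $\varepsilon$ are chosen small enough, $P$ is an embedded symplectic surface in $N\setminus(T\cup\Lambda)$. Near $T$ it consists of three annuli: a graph over the punctured $(\alpha,\beta)$-disk, and the cylinders
$$
A_+=\{\alpha>0,\ \beta=0,\ s=0\},\qquad A_-=\{\alpha<0,\ \beta=0,\ s=t+\tfrac12\}.
$$
\end{lemma}

\begin{proof}
The restriction of $\omega_N$ to the graph is
$$
(1-\alpha f_\beta)\,d\alpha\wedge d\beta+\varepsilon\,d\vartheta\wedge df .
$$
Differentiating the formula for $\vartheta$, we get
$$
2\vartheta_\beta-1=\frac{4h}{|(1-h)-(1+h)e^{2\pi i\beta}|^2}.
$$
The denominator is at least $4h^2$, so $|\alpha(2\vartheta_\beta-1)|\leq\frac12$ when $|\alpha|\leq\frac12$. The cutoff changes $\alpha f_\beta$ by $O(r_0)$. Thus $1-\alpha f_\beta\geq\frac14$ in this range if $r_0$ is small. For $|\alpha|\geq\frac12$ we have $1-\alpha f_\beta=1-|\alpha|>0$. The form $d\vartheta\wedge df=-d\vartheta\wedge d(\chi\beta)$ vanishes near the puncture and for $|\alpha|\geq\frac12$, so it has compact support in $\Pi$. Hence the graph is symplectic for small $\varepsilon$.

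Suppose that two points of the graph have the same image in $N$. They lie over $(\alpha,\beta)$ and $(\alpha-1,\beta')$ for some $\alpha\in(0,1)$, and
$$
t=f(\alpha,\beta)=f(\alpha-1,\beta'),\qquad \beta=\beta'+t .
$$
If $\alpha\leq\frac12$, then $t=-\beta'$, so $\beta=0$ and hence $t=\beta'=0$. If $\alpha\geq\frac12$, then $t=\beta$, so $\beta'=0$ and hence $t=\beta=0$. In both cases \eqref{eq:values} shows that the $s$-coordinates of the two points are $\frac12$ and $0$, a contradiction. So $P$ is embedded.

The surface misses $\Lambda$ because $f=\frac12$ when $\beta=\frac12$. Finally, applying $\Phi$ to the end $\alpha\to-1$ and $\Phi^{-1}$ to the end $\alpha\to1$ gives the cylinders $A_+$ and $A_-$.
\end{proof}

The cylinders $A_\pm$ lie over two opposite rays in the $(\alpha,\beta)$-disk. They meet each torus over these rays in a straight circle, and the classes of the two circles form a basis of $H_1(T)$.

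\subsection{The symplectic sum}
Let $\pi\colon E\to\C\textup{P}^1$ be the rational elliptic surface obtained by blowing up the base point of the pencil $(u:v)$ on $\widetilde S$. Its singular fibers are two nodal curves and an $\widetilde E_8$ fiber $\Theta_1\cup\dots\cup\Theta_9$, where $\Theta_1$ is the component of multiplicity one.

Take a K\"ahler form on $E$ with fiber area $\varepsilon$. As usual, we may make it a product over a small disk of regular values, by changing it by an exact form and adding the pullback of a large area form. Remove a smaller open disk from the base, and call the complementary disk $B$. Remove from $N$ the set $\{\alpha^2+\beta^2<\delta^2\}$, with $\delta$ small, and glue in $\pi^{-1}(B)$ using the product structure \eqref{eq:product}. This is the symplectic sum $(V,\omega)$ of $N$ and $E$ along $T$ and a fiber \cite{Go}.

We specify the gluing as follows. Extend the two rays under $A_\pm$ to disjoint paths $\ell_\pm$ in $B$ that end at the two nodal values. The monodromy of the $\widetilde E_8$ fiber has trace $1$, so the vanishing cycles of $\ell_\pm$ have intersection number $\pm1$. We may therefore identify the fibers with $T$ so that these vanishing cycles are isotopic to the circles of $A_\pm$.

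The canonical bundle of $N$ is trivialized by the coframe $ds,\,dt,\,d\alpha,\,d\beta-\alpha\,dt$. That of $\pi^{-1}(B)$ is trivialized by a meromorphic $2$-form with a pole along a removed fiber. On the common boundary both trivializations are, up to homotopy, invariant under translations of the torus. So the formula for the canonical class of a sum has no rim torus term, and
\begin{equation}\label{eq:KV}
K_V=K_N+K_E+2[T]=[T],
\end{equation}
where $[T]$ is the class of a fiber of $\pi$.

\subsection{Closing up the pants}
The part of $P$ that remains in $V$ has three boundary circles. We cap two of them with disks lying over $\ell_\pm$, and the third with a section over $B$.

\emph{The two disks.} Over a collar of $\partial B$ the form $\omega$ is a product. There, a family of circles in $T$ parametrized by a path sweeps out a surface on which the sign of $\omega$ is the sign of the normal velocity of the circles. Since $A_+$ is symplectic, its circles $\gamma$ move by translation in a definite normal direction.

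Let $\rho_c$ be the translations in that direction, normalized so that $\rho_1\gamma=\gamma$. Let $\varphi_\tau$ be an isotopy of $T$, stationary near its ends, that takes $\gamma$ to the vanishing cycle of $\ell_+$ defined by symplectic parallel transport. Continue $A_+$ across the collar by the circles
$$
\varphi_\tau(\rho_{c(\tau)}\gamma).
$$
Here $c$ is nondecreasing, starts with the given motion of the circles, has large derivative while $\varphi_\tau$ is moving, and comes to rest at an integer. These circles have nonnegative normal velocity and end at the vanishing cycle. From there on we follow the Lagrangian thimble of $\ell_+$.

This gives a disk $\Delta_+$ over $\ell_+$ that continues $A_+$ smoothly and on which $\omega\geq0$. We construct $\Delta_-$ in the same way.

\emph{The section.} The third annulus of $P$ defines a symplectic section $\sigma$ of $\pi$ over a thin collar of $\partial B$, disjoint from $\Delta_\pm$. Extend $\sigma$ along $\ell_\pm$, carrying it first by the isotopies just used and then by parallel transport. It remains disjoint from $\Delta_\pm$ and ends at smooth points of the nodal fibers. Extend it further to a neighborhood of $\partial B\cup\ell_+\cup\ell_-$.

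The rest of $B$ is a disk whose only singular fiber is the $\widetilde E_8$ fiber. If $m$ is the monodromy around this disk, then $m-1$ is invertible on $H_1(T;\Z)$, so all sections over its boundary are homotopic. Hence $\sigma$ extends over $B$, and we can make it agree with a holomorphic section near the $\widetilde E_8$ fiber.

Now add to $\omega$ a large multiple of $\pi^*\eta$. Here $\eta\geq0$ is a $2$-form on $B$ that vanishes near $\partial B$ and is positive on the compact set where $\sigma$ is not already symplectic. The new form is symplectic and is positive on $\sigma$. Its restrictions to $\Delta_\pm$ and to the fibers have not changed.

The union
$$
\Theta_0=P\cup\Delta_+\cup\Delta_-\cup\sigma
$$
is a smoothly embedded sphere in $V\setminus\Lambda$. It meets the $\widetilde E_8$ fiber in a single positive transverse point of $\Theta_1$. We have $\omega\geq0$ on $\Theta_0$, with strict inequality outside $\Delta_\pm$. Choose a $1$-form $\zeta$ on $\Theta_0$ with $d\zeta>0$ on $\Delta_\pm$, and extend it to $V$ with support away from $\Lambda$ and from the $\widetilde E_8$ fiber. After adding a small multiple of $d\zeta$ to $\omega$, the sphere $\Theta_0$ is symplectic.

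\begin{proof}[Proof of Proposition~\ref{prop:V}]
By \eqref{eq:KV} we have $K_V\cdot\Theta_0=1$, so the adjunction formula gives $\Theta_0^2=-3$. Thus $D=\Theta_0\cup\dots\cup\Theta_9$ has the required graph. After a small isotopy of the spheres, their intersections are $\omega$-orthogonal \cite{Go}.

We use the criterion of Li--Mak \cite{LM}, which is based on \cite{GaS}. It says that such a configuration has arbitrarily small concave neighborhoods if there are numbers $z_i>0$ with
$$
\omega(\Theta_j)=\sum_i z_i\,\Theta_i\cdot\Theta_j\qquad\text{for all } j.
$$
The intersection form of $D$ is unimodular, so these equations have a unique real solution. The class $[T]$ is a combination of $\Theta_1,\dots,\Theta_9$ with positive coefficients. Pairing with it gives $z_0=\omega(T)=\varepsilon>0$. Adding a multiple of $\pi^*\eta$ to $\omega$ adds a positive multiple of $[T]$ to $\sum z_i\Theta_i$. So the remaining $z_i$ are positive provided that the multiple of $\pi^*\eta$ was taken large enough.
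\end{proof}

\section{Homology balls via torus surgery}\label{s:balls}

Let $\mu$ be a meridian of $\Lambda$, and let $a$ be the Lagrangian pushoff of its $\alpha$-circle. For $n\in\Z$, let $V_n$ be the result of the torus surgery on $\Lambda\subset V$ that kills $a+n\mu$. For $n=\pm1$ this is a Luttinger surgery. Then $V_{\pm1}$ has a symplectic form that agrees with $\omega$ outside a small neighborhood of $\Lambda$ \cite{ADK}.

\begin{lemma}\label{lm:Vn}
Each $V_n$ is simply connected with $b_2(V_n)=10$. We have $b_1(V)=1$, and $[\Lambda]\neq0$ in $H_2(V;\Q)$.
\end{lemma}

\begin{proof}
Write $N=S^1\times N^3$, where $S^1$ is the $s$-circle. The $3$-manifold $N^3$ fibers over the $t$-circle, and its monodromy is a Dehn twist along the $\beta$-circle. So it is obtained from $T^3$ by $\pm1$ surgery on a circle in the $\beta$-direction. The tori $T$ and $\Lambda$ are the products of $S^1$ with circles in the $t$- and $\alpha$-directions. The Lagrangian framing of the latter circle is the framing given by the fiber.

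The complement of three disjoint coordinate circles in $T^3$ is the complement of the Borromean rings. Under this identification, the linear pushoffs of the circles are the meridians of the rings, and the meridians of the circles are the longitudes of the rings. The surgery on the $\beta$-circle is thus $\pm1$ surgery on one ring, and killing $a+n\mu$ is $\pm1/n$ surgery on another. Together these turn the third ring into a twist knot $J_n\subset S^3$. Therefore
$$
V_n=\pi^{-1}(B)\cup\big(S^1\times(S^3\setminus\nu J_n)\big).
$$
The first piece is the complement of a regular fiber in $E(1)$, which is simply connected. The fundamental group of the second piece is normally generated by its boundary. So $\pi_1(V_n)=1$, and $b_2(V_n)=10$ because the Euler characteristic is $12$.

In the same way, $H_1(V)$ is the quotient of $H_1(N)=\Z\langle\alpha,t,s\rangle$ by $t$ and $s$. Finally, the torus $\{\alpha=\frac12,\ s=0\}$ survives in $V$ and meets $\Lambda$ transversely in one point.
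\end{proof}

Let $\nu D$ be the concave neighborhood from Proposition~\ref{prop:V}, and put
$$
W=V\setminus\nu D,\qquad W_n=V_n\setminus\nu D .
$$
The star-shaped graph $D$ has legs $\frac21,\frac32,\frac{13}{11}$ and central weight $-2$, while $\Gamma$ has legs $\frac21,\frac31,\frac{13}2$ and central weight $-1$. The two graphs are dual, so $\partial W=\partial W_n=Y$ with the orientation of the link; see also \cite[Section 3]{MT}.

\begin{lemma}\label{lm:Wn}
Each $W_n$ is an integral homology ball, and $\pi_1(W_n)$ is normally generated by the image of $\pi_1(Y)$. The manifolds $W$ and $W_{\pm1}$ are strong symplectic fillings of the canonical contact structure on $Y$.
\end{lemma}

\begin{proof}
The plumbing $\nu D$ is simply connected, has $b_2=10$, and is bounded by a homology sphere. So the first sentence follows from Lemma~\ref{lm:Vn}, by the Mayer--Vietoris and van Kampen theorems. The manifolds $W$ and $W_{\pm1}$ have convex boundary, which is therefore tight. By \cite[Theorem 1.7]{MT}, the manifold $Y$ has exactly two tight contact structures up to isotopy, and they are contactomorphic.
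\end{proof}

In particular, $W_1$ is the filling promised in Proposition~\ref{prop:filling}.

\section{Constructing exotic $4$-manifolds with the integral blowdown}\label{s:exotic}

Fix a K\"ahler form on the surface $X$ of Section~\ref{s:delpezzo}. The configuration $\Gamma$ is negative definite. After a small isotopy making its intersections orthogonal, it has a convex neighborhood $\nu\Gamma$ disjoint from $\nu E_8$ \cite{GaS}. By the uniqueness result of \cite{MT} just quoted, the boundary of this neighborhood is contactomorphic to $\partial W$. Using one such contactomorphism for all the gluings, define
$$
Z=(X\setminus\nu\Gamma)\cup_YW,\qquad Z_n=(X\setminus\nu\Gamma)\cup_YW_n,\qquad M_n=Z_n\setminus\nu E_8=X^\circ\cup_YW_n .
$$
After rescaling the form on $W$ and inserting a piece of the symplectization, we obtain a symplectic form on $Z$. It agrees with the K\"ahler form on $X\setminus\nu\Gamma$, and $\Lambda$ is Lagrangian for it. The manifold $Z_n$ is the result of the surgery on $\Lambda\subset Z$ that kills $a+n\mu$. In particular $Z_{\pm1}$ are symplectic.

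\begin{lemma}\label{lm:homeo}
Each $M_n$ is homeomorphic to $M$, and each $Z_n$ is homeomorphic to $\cptwo\#8\cptwobar$. The canonical class of $Z_{\pm1}$ is $\kappa$, and it pairs positively with the symplectic form.
\end{lemma}

\begin{proof}
By Lemmas~\ref{lm:pi1} and~\ref{lm:Wn}, the manifold $M_n$ is simply connected, and $H_2(M_n)=H_2(X^\circ)$. By Lemma~\ref{lm:kappa}, this group is generated by the class $\kappa$ of square $1$. The boundary of $M_n$ is $-\Sigma(2,3,5)=\partial M$.

Compact simply connected $4$-manifolds bounded by a given homology sphere are classified up to homeomorphism by the intersection form and the Kirby--Siebenmann invariant \cite{Fr, Bo}. The latter vanishes for smooth manifolds, so $M_n$ is homeomorphic to $M$. Likewise $Z_n$ is simply connected, with an odd form of type $(1,8)$.

The canonical class and the symplectic form of $Z_{\pm1}$ agree with those of $X$ on $X\setminus\nu\Gamma$, which carries all of the second homology. So the last statement follows from Lemma~\ref{lm:kappa}.
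\end{proof}

We recall the facts about Seiberg--Witten invariants that we need. For a simply connected manifold with $b^+=1$ and $b^-\leq9$, the small-perturbation invariant $\SW^0$ does not depend on the metric. Up to sign it is a diffeomorphism invariant, and it vanishes for $\cptwo\#8\cptwobar$. By Taubes \cite{Ta1}, we have $\SW^0(K)=\pm1$ if the manifold is symplectic with $K\cdot[\omega]>0$. See \cite{Sz} or \cite[Section 3]{MT} for these statements. For a symplectic manifold with $b^+>1$, we have $\SW(K)=\pm1$, and the only basic classes $k$ with $k\cdot[\omega]=K\cdot[\omega]$ are among $\pm K$ \cite{Ta1, Ta2}.

We also use the surgery formula of Morgan--Mrowka--Szab\'o \cite{MMS}, in the form applied in \cite{FPS}. Fix a spin$^c$ structure on $Z\setminus\nu\Lambda$ that is trivial on the boundary. For each of the fillings $Z$ and $Z_n$ of this manifold, let $\sw$ be the sum of the Seiberg--Witten invariants of all extensions of this structure. Then, with compatible orientations,
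\begin{equation}\label{eq:MMS}
\sw(Z_n)=\sw(Z_0)+n\,\sw(Z).
\end{equation}
For the fillings with $b^+=1$, the invariants are taken in the chamber determined by a fixed class of positive square in $Z\setminus\nu\Lambda$. We use the class $\kappa$ for this purpose.

\begin{prop}\label{prop:SW}
For every $n\in\Z$ we have $|\SW^0(Z_n,\kappa)|=|n|$.
\end{prop}

\begin{proof}
Apply \eqref{eq:MMS} to the restriction of the canonical spin$^c$ structure of $Z$. The core torus of the surgery lies in the homology ball $W_n$, so it is nullhomologous in $Z_n$. Hence the extension to $Z_n$ is unique. Its first Chern class is $-\kappa$, and so $\sw(Z_n)=\pm\SW^0(Z_n,\kappa)$.

The manifold $Z$ has Euler characteristic $11$ and signature $-7$, as do the $Z_n$. It has $b_1=1$ by Lemma~\ref{lm:Vn}. Thus $b^+(Z)=2$ and $K_Z^2=1$. Up to sign, the extensions to $Z$ have Chern classes $K_Z+2i[\Lambda]$, for $i\in\Z$. Since $\Lambda$ is Lagrangian, all of these have the same pairing with the symplectic form as $K_Z$. None of them equals $-K_Z$, because $K_Z^2\neq0=[\Lambda]^2$. Also $[\Lambda]$ has infinite order, by Lemma~\ref{lm:Vn}. By Taubes' theorems only $i=0$ contributes, and $\sw(Z)=\pm1$.

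By Lemma~\ref{lm:homeo}, both $\sw(Z_1)$ and $\sw(Z_{-1})$ equal $\pm1$. By \eqref{eq:MMS} they differ by $\pm2$, so their average $\sw(Z_0)$ is zero. Now \eqref{eq:MMS} gives the result.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lm:homeo}, all the $M_n$ are homeomorphic to $M$. Suppose that $g\colon M_n\to M_{n'}$ is a diffeomorphism. It preserves orientation, since both intersection forms are positive definite. Every diffeomorphism of the Poincar\'e sphere is isotopic to the identity \cite{BO}, so $g$ extends over the $E_8$ plumbing to a diffeomorphism $Z_n\to Z_{n'}$. The extension takes $\kappa$ to $\pm\kappa$, because $\kappa$ generates the second homology of both $M_n$ and $M_{n'}$. Proposition~\ref{prop:SW} then gives $|n|=|n'|$.

It remains to compare $M_n$ with $M$. The trace $M$ is obtained from the nucleus of $E(1)$ by blowing down the section, and the complement of the nucleus is the $E_8$ plumbing \cite[Chapters 7 and 8]{GS}. So $M\cup\nu E_8=\cptwo\#8\cptwobar$, whose invariant $\SW^0$ vanishes. The same argument shows that $M_n$ is not diffeomorphic to $M$ when $n\neq0$.
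\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sympl}]
By Lemma~\ref{lm:homeo}, the symplectic manifold $Z_1$ is homeomorphic to $\cptwo\#8\cptwobar$ and satisfies $K^2=1$ and $K\cdot[\omega]>0$. The spheres of the $E_8$ configuration are complex curves in $X\setminus\nu\Gamma$, so they are symplectic in $Z_1$. Their complement deformation retracts to $M_1$, which is simply connected. Finally, $\SW^0(Z_1,\kappa)=\pm1$, so $Z_1$ is not diffeomorphic to a rational surface.
\end{proof}

\end{document}
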